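# The parameter count determines generic rank and uniqueness for almost all tensor formats

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost all tensor formats of each order $d\ge3$, we prove that every secant variety of the Segre variety has the expected dimension, and that a general tensor of any subgeneric rank has a unique rank decomposition. This proves the Abo–Ottaviani–Peterson conjecture and the generic identifiability conjecture for these formats. They include all but finitely many formats $n\times\dots\times n$ with $n\ge3$. We prove the same statements for decompositions into terms of multilinear rank $(1,L,L)$.

## 1. Introduction

Let $V=V_1\otimes\dots\otimes V_d$, where $d\ge3$ and $V_f=\mathbb C^{n_f}$ with $n_f\ge2$. Fix $L\le\min(n_1,n_2)$, and assume that $L=1$ or $d=3$. A *term* is a tensor $E\otimes a_3\otimes\dots\otimes a_d$, where $E\in V_1\otimes V_2$ has rank at most $L$. The terms form an irreducible cone $X$. Put
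$$N=\prod_f n_f,\qquad m=\dim X=L(n_1+n_2-L)+\sum_{f\ge3}(n_f-1).$$
For $L=1$, sums of terms are rank decompositions. For $d=3$, they are the multilinear rank-$(1,L,L)$ decompositions studied by Domanov and De Lathauwer [DD], with $(I,J,K)=(n_3,n_1,n_2)$.

Let $\sigma_R$ be the closure of the set of sums of $R$ terms. Call the format **regular** if:

* **(R1)** $\dim\sigma_R=\min(Rm,N)$ for every $R$.
* **(R2)** Whenever $Rm<N$, a general element of $\sigma_R$ is a sum of $R$ terms in exactly one way, up to order.

Property (R1) implies that the generic rank is $\lceil N/m\rceil$. Uniqueness is impossible when $Rm>N$. Property (R2) also gives uniqueness for almost all real choices of the terms, since real points are Zariski dense.

For $L=1$, Abo, Ottaviani and Peterson [AOP] conjectured (R1) for all formats other than the unbalanced ones and a short explicit list. Friedland [Fr] conjectured the resulting formula for the generic rank when $d=3$. The corresponding conjecture for (R2) is in [BCO, COV].

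### Previous results

* Strassen [St] and Lickteig [Li] proved (R1) for $n\times n\times n$ with $n\ne3$, and for some special families. Catalisano, Geramita and Gimigliano [CGG] proved it for $2\times\dots\times2$ with $d\ge5$.
* For $n\times\dots\times n$, the dimension statement is proved in [AOP] outside a window of about $n$ values of $R$.
* Blomenhofer and Casarotti [BC] proved it when $|R-N/m|\ge m$. Their theorem applies to all formats and all $L$.
* For $d=3$, $L=1$ and all $n_f\ge4$, uniqueness is known for $R\le N/m-\max n_f$ [St, BCO].
* Massarenti and Mella [MM] deduce uniqueness for $R$ terms from $\dim\sigma_{R+1}=(R+1)m$. This cannot reach the last rank in (R2) unless $m$ divides $N$.
* Chiantini, Ottaviani and Vannieuwenhoven [COV] verified the identifiability conjecture by computer for $N\le15000$.
* For general $L$, uniqueness is proved in [DD] for $R\le\min(I,(J-L)(K-L))$, and for $RL\le\min(K,(I-1)(J-1))$ when $J\ge2L$. That paper also discusses the parameter count $Rm<N$, and shows that it is not sufficient for $2\times8\times7$ tensors with $L=3$.

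### New results

Consider the condition
$$\min\big(n_1,\dots,n_d,\;N/m^2\big)\ \ge\ C\,m^{1/3}.\tag{1}$$

**Theorem 1.** *Let $L=1$. For every $d\ge3$ there is $C=C(d)$ such that every format satisfying (1) is regular.*

**Theorem 2.** *Let $d=3$. For every $L$ and every $\delta>0$ there is $C=C(L,\delta)$ such that every format satisfying (1) and $n_3\ge\delta\max(n_1,n_2)$ is regular.*

**Theorem 3.** *Let $L=1$. There is an absolute constant $C$ such that every format, of any order, with $\max n_f\ge3$ and $N\ge Cm^4$ is regular.*

**Corollary.**

1. *For fixed $d$ and $L$, the proportion of regular formats among those with all $n_f\le n$ tends to $1$ as $n\to\infty$.*
2. *Let $L=1$. Among the formats of all orders $d\ge3$ with $\min n_f\ge3$ and $\max n_f\le(\min n_f)^{7/5}$, all but finitely many are regular.*
3. *For fixed $L$ and large $n$, a general sum of $R$ terms of multilinear rank $(1,L,L)$ in format $n\times n\times n$ has a unique decomposition whenever $R\big((2L+1)n-L^2-1\big)<n^3$.*

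*Proof.* For fixed $\varepsilon>0$ and large $n$, condition (1) holds when all $n_f$ lie in $[\varepsilon n,n]$. This gives 1 and 3. For 2, put $a=\min n_f$. Then $N/m^2\ge a^{3/5}/d^2$ and $m^{1/3}\le d\,a^{7/15}$, so Theorem 1 handles $d\le5$. Also $N/m^4\ge a^{d-26/5}/d^4$, so Theorem 3 handles $d\ge6$. ∎

We do not prove the two conjectures in full. Small formats, very thin formats and nearly unbalanced formats are not covered, and we have not computed the constants. We also do not treat unequal block sizes, or uniqueness when $Rm=N$.

### Method

The classical approach splits one factor into blocks and treats each block separately [St, BCS, AOP]. Rounding errors then leave a window of undecided ranks.

We allow every block to have the wrong number of points. A failure of (R1) or (R2) gives a relation among tangent vectors that satisfies additional orthogonality conditions, and these conditions survive the splitting. We differentiate the limiting relation with respect to the points in the other blocks. This produces more linear forms with prescribed tangencies than can exist, by a margin larger than the rounding errors.

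We prove each theorem along a sequence of formats for which the hypothesis holds with $C\to\infty$. Asymptotic notation refers to this sequence. Implied constants depend only on $d,L,\delta$, and are absolute in the case of Theorem 3.

## 2. Preliminaries

### Notation

The group $\prod \mathrm{GL}(V_f)$ has a dense orbit in $X$. Its Lie algebra is $\mathfrak g=\bigoplus\operatorname{End}(V_f)$. For $x$ in the dense orbit, define:

* $A_f(x)\subset V_f$, the space of contractions of $x$ along all factors except $f$;
* $\Xi_f(x)\subset\bigotimes_{g\ne f}V_g$, the space of contractions of $x$ along factor $f$.

Both have dimension $L_f$, where $L_1=L_2=L$ and $L_f=1$ otherwise. The tangent space to $X$ at $x$ is
$$T_x=\mathfrak gx=\sum_fV_f\otimes\Xi_f(x).$$
Let $X_f$ be the cone of all contractions of terms along factor $f$. It is the cone of tensors of rank at most one, except that for $d=f=3$ it is the cone of matrices of rank at most $L$.

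Write $V=W\otimes U$ with $U=V_d$. Put $Y=X_d\subset W$, and let $Y^\circ$ be its dense orbit. From now on,
$$D=\dim W,\qquad K=n_d,\qquad u=\dim Y-1,\qquad s=D/m.$$
Then $m=u+K$, $N/m=Ks$, and $T_{y\otimes c}=T_y\otimes c+y\otimes U$.

### Generic points

Write $\operatorname{td}(p/k)$ for the transcendence degree of a complex tuple $p$ over a finitely generated field $k$. A point of an irreducible variety is *generic over $k$* if this degree equals the dimension of the variety. The default field is $\mathbb Q$, and several generic points are always meant to be jointly generic. It suffices to check (R1) and (R2) at generic tuples. We use two standard facts.

**(D)** As $\partial$ ranges over the derivations of $\mathbb C$ over $k$, the vectors $\partial p$ form a space of dimension $\operatorname{td}(p/k)$. If $p$ is a smooth point of a variety defined over $k$, this space lies in the tangent space, with equality if $p$ is generic.

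**(G)** Suppose $p_1,\dots,p_t$ lie on an irreducible variety $Z$ defined over $k$, and $\operatorname{td}(p_1,\dots,p_t/k)\ge t\dim Z-e$. Then all but at most $e$ of the $p_i$ are generic over $k(p_1,\dots,p_{i-1})$.

### Three lemmas

**Lemma 2.1.** *Suppose $n_1,n_2\ge2L$ and $jL_f+\dim X_f<N/n_f$. For generic terms $x_1,\dots,x_j$, the sum $\sum_i\Xi_f(x_i)$ is direct, and every element of $X_f$ in it lies in one summand.*

*Proof.* For $L_f=1$ this is the trisecant lemma [CC, 2.6]: if an irreducible cone $Z$ spans $\mathbb C^M$ and $j+\dim Z<M$, then the span of $j$ general points of $Z$ meets $Z$ only in their multiples.

Otherwise $d=3$ and, say, $f=1$. Then $\Xi_1(x_i)=B_i\otimes c_i$ for generic $L$-dimensional $B_i\subset V_2$ and generic $c_i\in V_3$. Suppose $\zeta=\sum_{i\in J}\beta_i\otimes c_i$ has rank at most one, where $0\ne\beta_i\in B_i$ and $|J|\ge2$.

If $|J|\le n_3$, these $c_i$ are independent. The $\beta_i$ are then proportional, which is impossible. If $|J|>n_3$, these $c_i$ span $V_3$. Derivations fixing the $c_i$ move the $\beta_i$ arbitrarily modulo $B_i$. So the vectors $\partial\zeta$ span $V_2\otimes V_3$ modulo $\sum B_i\otimes c_i$. By (D), $n_2n_3\le jL+\dim X_1$, a contradiction. ∎

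The next lemma is a crude estimate, proved by the classical splitting method.

**Lemma 2.2.** *Fix $d$, $L$ and $0<\varepsilon<1$. If $n_1=\max n_f$ and all $n_f$ are sufficiently large, then the tangent spaces at $\lfloor(1-\varepsilon)N/m\rfloor$ generic terms are independent.*

*Proof.* Fix a large integer $b=b(d,\varepsilon)$. Enlarging $V_f$ to $V_f\oplus V'$ preserves independence, because it adds the independent spaces $V'\otimes\Xi_f(x_i)$. We may therefore discard boundedly many dimensions, and split $V_2$ into summands of dimension $bL$ and each $V_f$, $f\ge3$, into summands of dimension $b$. This splits $V$ into *boxes* $V_1\otimes Q$, where $Q=Q_2\otimes\dots\otimes Q_d$.

Put $m'=\sum L_fn_f$ and $\mu=Ln_1/m'\in[1/d,1]$. Let $\theta$ be the largest multiple of $b^{2-d}$ not exceeding $(1-\varepsilon/2)\mu$. Place $g=\theta b^{d-1}$ general terms in each box. Their total number is
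$$\theta N/(Ln_1)\ge(1-\varepsilon/2-d/b)\,N/m'.$$
This is enough, since $m'/m\to1$.

Each tangent space is the direct sum of its pieces in the boxes. Independence within one box is an open condition, so we may check it by a specialization adapted to that box. Call $Q_f\otimes(\text{a rank-one tensor in the other factors of }Q)$ an *$f$-line*. A box receives three kinds of pieces.

* Each of its own terms $x_i$ contributes $V_1\otimes\Xi_i$ plus a subspace of $A_1(x_i)\otimes\Gamma_i$. Here $\Xi_i=\Xi_1(x_i)$ and $\Gamma_i=\sum_{f\ge2}\operatorname{End}(Q_f)\,\Xi_i$.
* Fewer than $gn_2/(bL)$ other terms $x$ contribute $A_1(x)\otimes(\text{a 2-line})$.
* For each $f\ge3$, fewer than $gn_f/b$ other terms contribute a piece of dimension $b$. After specializing $E$ to rank one, this piece is $a\otimes(\text{an }f\text{-line})$ with $a\in V_1$.

View $Q$ as a grid of $b^{d-1}$ coordinate cells of dimension $L$. The $\Xi_i$ can be specialized to distinct cells, so the sum $\Xi=\sum\Xi_i$ is direct. For a given $i$, the other cells can be kept off the axis-parallel lines through cell $i$, because $(1-\theta)b^{d-1}\ge db$. Hence $\Gamma_i/\Xi_i$ injects into $Q/\Xi$ for general terms. For a given $f$, the cells can be chosen to fill whole lines in direction $f$, because $b$ divides $g$. Hence $(1-\theta)\dim Q/\dim Q_f$ general $f$-lines are independent modulo $\Xi$.

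Now work modulo $V_1\otimes\Xi$ and assign basis vectors of $V_1$ to the pieces. Give $L$ private vectors to each of the box's own terms. Give $L$ vectors to each batch of $(1-\theta)b^{d-2}$ pieces of the second kind. For each $f\ge3$, give one vector to each batch of $(1-\theta)Lb^{d-2}$ pieces of the third kind. The pieces are then independent. The number of basis vectors used is at most
$$\frac{\theta}{1-\theta}\cdot\frac{m'-Ln_1}{L}+O(1)=\frac\theta\mu\cdot\frac{1-\mu}{1-\theta}\,n_1+O(1)\le(1-\varepsilon/2)n_1+O(1)\le n_1.\qquad∎$$

For $h\in W^*$, put $\operatorname{Sing}h=\{y\in Y^\circ:h(T_y)=0\}$.

**Lemma 2.3.** *Let $c\ge0$ be an integer. If $h\ne0$ vanishes at $t>cD\sum_{f<d}1/n_f$ generic points of $Y$, then $\operatorname{Sing}h$ has codimension greater than $c$ in $Y$.*

*Proof.* Suppose not, and let $W_0$ be the span of $\operatorname{Sing}h$. For $y\in\operatorname{Sing}h$ and any derivation, $(\partial h)(y)=-h(\partial y)=0$. Thus $\operatorname{td}(h/\mathbb Q)\le D-\dim W_0$. Vanishing at $t$ generic points forces $\operatorname{td}(h/\mathbb Q)\ge t$. In particular $t\le D$, so $c<n_f$ for $f<d$. To reach a contradiction it suffices to show that $\dim W_0\ge\prod_{f<d}(n_f-c)$.

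The subspaces of dimension $\dim W_0$ that meet $Y$ in codimension at most $c$ form a closed invariant subset of a Grassmannian. By Borel's fixed point theorem, one of them is Borel-fixed. It is spanned by basis tensors whose index set is closed under lowering indices.

Suppose this set omits $(n_1-c,\dots,n_{d-1}-c)$. Then all elements of the subspace vanish on a corner box of side $c+1$. That condition has codimension at least $c+1$ in $Y$. For $L=1$, one factor vector must have $c+1$ zero coordinates. For $d=3$, write $E=PQ^{\mathsf T}$ with $L$ columns in each factor. Either the last $c+1$ rows of $P$ vanish, or they impose at least $c+1$ linear conditions on $Q$.

So the index set contains $(n_1-c,\dots,n_{d-1}-c)$, which gives the bound. ∎

## 3. Reduction to one proposition

For generic terms $x_i=y_i\otimes c_i$, put
$$T=\sum_iT_{x_i},\qquad H_i=\{v\in T_{x_i}:\mathfrak gv\subset T\}.$$
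The space $H_i$ is the common kernel of the Hessians at $x_i$ of the forms in $T^\perp$, as used in [COV].

**Proposition 3.1.** *Assume the hypotheses of Theorem 1, 2 or 3, and let $|r-N/m|\le2$.*

*(a) For generic $x_1,\dots,x_r$, either $T=V$ or the sum $T$ is direct.*

*(b) For generic $x_0,\dots,x_r$, suppose the sum $T$ is direct and $T\ne V$. If $\varphi\in\mathfrak g$ and $\varphi x_0\in H_0$, then $\varphi^2x_0\in T_{x_0}$.*

*(c) In the situation of (b), let $d=3$ and put*
$$A^\sharp=\{\alpha:\alpha\otimes V_2\otimes c_0\subset T\},\qquad B^\sharp=\{\beta:V_1\otimes\beta\otimes c_0\subset T\}.$$
*Then $A^\sharp\otimes B^\sharp\otimes c_0\subset T_{x_0}$.*

### The proposition implies the theorems

By Terracini's lemma, $\dim\sigma_R=\dim T$ for $R$ generic terms. Part (a), for $r=\lfloor N/m\rfloor$ and $r=\lceil N/m\rceil$, therefore gives (R1).

For (R2) it suffices to treat the largest $R$ with $Rm<N$, since adding generic terms preserves non-uniqueness. Put $r=R-1$. We first show that, for some $f$,
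$$H_0\subset V_f\otimes\Xi_f(x_0).\tag{2}$$

Let $L=1$ and $x_0=\bigotimes a_f$. Reducing $\varphi^2x_0\in T_{x_0}$ modulo $a_f$ and $a_g$ shows that at most one $\varphi_fa_f$ lies outside $\mathbb Ca_f$. So the linear space $H_0$ lies in the union of the spaces in (2), and hence in one of them.

Let $d=3$. Reducing modulo $y_0$ and $c_0$ shows in the same way that $H_0\subset y_0\otimes U$ or $H_0\subset T_{y_0}\otimes c_0$. The first case is (2). In the second, applying $\operatorname{End}(V_2)$ and $\operatorname{End}(V_1)$ to $H_0$ gives $H_0\subset A^\sharp\otimes B^\sharp\otimes c_0$. By (c), $A^\sharp=A_1(x_0)$ or $B^\sharp=A_2(x_0)$, and (2) follows.

By symmetry, (2) holds at every $x_i$ with the same $f$.

Now suppose $p=\sum x_i=\sum x'_k$, with $R$ terms in each sum. Since $\operatorname{td}(p/\mathbb Q)=Rm$, the tuple $(x'_k)$ is also generic. By (D), both sums of tangent spaces equal the space of all $\partial p$. In particular $T_{x'_k}\subset T$.

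Write $x'_k=\sum v_i$ with $v_i=\varphi_ix_i$. Given $i$ and $\psi\in\mathfrak g$, choose a derivation with $\partial x_i=\psi x_i$ that fixes the other $x_j$. Modulo $T$,
$$0\equiv\partial x'_k\equiv\varphi_i\psi x_i\equiv\psi v_i.$$
So $v_i\in H_i$, and (2) gives $\Xi_f(x'_k)\subset\sum_i\Xi_f(x_i)$.

Lemma 2.1 applies, because $N/n_f-RL_f>(N/m^2)(m-L_fn_f)$ and $\dim X_f\le2(m-L_fn_f)$. Hence $x'_k\in V_f\otimes\Xi_f(x_{i(k)})$ for some index $i(k)$. The spaces $V_f\otimes\Xi_f(x_i)$ are independent, so $x_i=\sum_{i(k)=i}x'_k$. Thus $k\mapsto i(k)$ is surjective, hence bijective, and the two decompositions agree. This proves (R2). ∎

### Null tuples

Regard $v\in V$ as a map $U^*\to W$, and $F\in V^*$ as a map $W\to U^*$. Call $(v_1,\dots,v_r)\in\bigoplus T_{x_i}$ *null* if $F\circ v_i=0$ for all $i$ and all $F\in T^\perp$. For $v_i=\xi_i\otimes c_i+y_i\otimes\gamma_i$, this means $\xi_i\otimes U\subset T$.

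The following is an infinitesimal form of Terracini's observation on contact loci; compare [CC].

**Lemma 3.2.** *Let $z=\sum_{i=1}^rv_i$ with $v_i\in T_{x_i}$. If $\partial z\in T$ for every derivation fixing $x_0$ (when $x_0$ is present), then $(v_i)$ is null.*

*Proof.* Take a derivation with $\partial c_i=\gamma$ that fixes all $y_j$ and all other $c_j$. Then $\partial z\equiv\xi_i\otimes\gamma$ modulo $T$. ∎

Let $\mathcal Z(x)$ be the closure of $\{\varphi^2x+\psi x:\varphi,\psi\in\mathfrak g\}$. It is a cone. Its dimension is at most $2\dim X$, because $\varphi^2x$ modulo $T_x$ depends only on $\varphi x$.

Suppose $T\ne V$. Each part of Proposition 3.1 says that a polynomial map from a linear space $P$ to $\bigoplus_{i\ge1}T_{x_i}$ is zero:

* In (a), $P$ is the space of relations $\sum v_i=0$, and the map is the inclusion.
* In (b), $P=\{\varphi:\varphi x_0\in H_0\}$, and the map takes the components of $\varphi^2x_0\in T$.
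* In (c), $P=A^\sharp\oplus B^\sharp$, and the map takes the components of $\alpha\otimes\beta\otimes c_0\in T$.

All values of these maps are null, by Lemma 3.2. This is immediate in (a) and (c). In (b),
$$\partial(\varphi^2x_0)=2(\partial\varphi)(\varphi x_0)+[\varphi,\partial\varphi]x_0\in T.$$
The sum $z=\sum_{i\ge1}v_i$ is zero in (a), and lies in $\mathcal Z(x_0)$ in (b) and (c). For (c), use $\varphi=\varphi_1+\varphi_2$ with $\varphi_1,\varphi_2$ of rank one.

## 4. Degeneration to blocks

Assume that $T\ne V$ and that one of these maps is nonzero. We will derive a contradiction.

Choose a coordinate splitting $U=\bigoplus U_l$ and a partition $\{1,\dots,r\}=\bigsqcup S_l$. The *type* of block $l$ is $(\kappa_l,\nu_l)=(\dim U_l,|S_l|)$. A superscript $l$ denotes the component in block $l$.

Let $y_i\in Y$ and $e_i\in U$, for $0\le i\le r$, be generic, and let $k_1$ be the field they generate. Let $\tau$ be transcendental over $k_1$. Put $c_0=e_0$, and for $i\in S_l$ put
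$$c_i(\tau)=e_i^l+\tau(e_i-e_i^l).$$
The resulting terms are generic, so Section 3 applies over $k_1(\tau)$.

In each of $P$ and $T^\perp$, consider the lattice of vectors regular at $\tau=0$. Take a general integer combination of a basis of each lattice. This gives a null tuple $(v_i)$ and a form $F$. Each component $v_i^l$ or $F^l$ has the least order in $\tau$ that it attains on the lattice.

Permute blocks of equal type, and points within blocks. Such a permutation acts on the field $k_1(\tau)$ and on the summands of $U$. The combined action permutes the terms, fixes $x_0$, and preserves both lattices. So the least orders are invariant under these permutations.

Rescale $F$ and the tuple $(v_i)$ to have order zero, and set $\tau=0$. From now on, $c_i=e_i^l$ and $x_i=y_i\otimes c_i$ for $i\in S_l$. We obtain data over $k_1$ with two properties.

**(L1)** We have $F\ne0$ and $(v_i)\ne0$. For $1\le i\le r$, we have $v_i\in T_{x_i}$, $F(T_{x_i})=0$ and $F\circ v_i=0$. The sum $z=\sum v_i$ lies in $\mathcal Z(x_0)$, and is zero in case (a).

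**(L2)** Whether $F^l=0$ depends only on the type of $l$. Whether $v_i^l=0$ depends only on the type of $l$, the type of the block containing $i$, and whether $i\in S_l$.

Let $\mathcal F_l\subset(W\otimes U_l)^*$ be the annihilator of the spaces $T_{y_i}\otimes c_i+y_i\otimes U_l$ for $i\in S_l$. Let $\mathcal N_l\subset\mathcal F_l$ consist of the forms that also vanish on $y_j\otimes U_l$ for all $1\le j\le r$. Then $F^l\in\mathcal N_l$. In block $l$, the relation reads
$$\sum_{i\in S_l}\xi_i\otimes c_i+\sum_{j=1}^ry_j\otimes\gamma_j=z^l,\qquad \xi_i\in T_{y_i},\quad\gamma_j\in U_l.\tag{3}$$
Here $F(\xi_i)=0$, and $v_j^l=y_j\otimes\gamma_j$ for $j\notin S_l$. The vector $z^l$ lies in the cone $\mathcal Z(y_0\otimes c_0^l)$ of the format $W\otimes U_l$, which has dimension at most $2(u+\kappa_l)$.

Fix two blocks $l\ne l'$. Put
$$G=F^{l'},\qquad T_j^G=T_{y_j}\cap\ker G,\qquad \varrho_j=\operatorname{rank}(G|_{T_{y_j}}).$$
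Let $J$ be the set of indices in $\{1,\dots,r\}$ outside $S_l\cup S_{l'}$. Let $\mathcal M\subset(W\otimes U_l)^*$ be the annihilator of
$$y_j\otimes U_l\ \ (1\le j\le r),\qquad T_i^G\otimes c_i\ \ (i\in S_l),\qquad T_j^G\otimes\gamma_j\ \ (j\in J).$$
The key point is that the last family imposes very few conditions.

**Lemma 4.1.**
$$\dim\mathcal M\ \ge\ \kappa_l(D-r)-\nu_lu+\sum_{i\in S_l}\varrho_i-\dim\mathcal N_{l'}-2(u+\kappa_l).$$

*Proof.* Let $\Theta$ be the span of the first two families. Then $\dim\Theta\le r\kappa_l+\sum_{i\in S_l}(u-\varrho_i)$.

For $\eta\in\bigoplus_{j\in J}T_j^G$, let $\partial_\eta:k_1\to\mathbb C$ be the derivation with $\partial_\eta y_j=\eta_j$ for $j\in J$ that fixes the other generators. It depends linearly on $\eta$. Since $(\partial_\eta G)(y_j)=-G(\eta_j)=0$ for $j\in J$, we have $\partial_\eta G\in\mathcal N_{l'}$. By (D), the conditions $\partial_\eta G=0$ and $\partial_\eta z^l=0$ therefore cut out a subspace of codimension at most $\dim\mathcal N_{l'}+2(u+\kappa_l)$.

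For $\eta$ in this subspace, differentiating $G(\xi_i)=0$ gives $\partial_\eta\xi_i\in T_i^G$. Differentiating (3) then gives $\sum_{j\in J}\eta_j\otimes\gamma_j\in\Theta$. So the third family adds at most $\dim\mathcal N_{l'}+2(u+\kappa_l)$ dimensions to $\Theta$. ∎

We will repeatedly use $|r-Ks|\le2$ and $|D-r-us|\le2$.

## 5. Proof of Proposition 3.1 for Theorems 1 and 2

In Theorem 1, take $n_d$ to be the largest dimension. In both theorems, arrange that $n_1=\max_{f<d}n_f$. Then $K\ge\delta'u$ for a constant $\delta'>0$. Put $\kappa=\lfloor u^{1/3}\rfloor$. Then $\kappa\to\infty$, and (1) gives
$$\kappa=o(s),\qquad\kappa=o(n_f),\qquad u=o(\kappa^2s),\qquad\kappa^2s=o(us).\tag{4}$$
Also $r=\Omega(D)$, and in particular $r=\Omega(us)$.

For $\rho\le\kappa+1$, the value of $N/m$ in the format $W\otimes\mathbb C^\rho$ is $\rho D/(u+\rho)\ge(1+\delta'-o(1))\rho s$. So Lemma 2.2 gives constants $0<\varepsilon\le1/2$ and $\rho_0$ with the following property.

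**(I)** For $\rho_0\le\rho\le\kappa+1$, the tangent spaces at $\lfloor(1+\varepsilon)\rho s\rfloor$ generic terms of $W\otimes\mathbb C^\rho$ are independent. The same holds after replacing each $n_f$, $f<d$, by $n_f-L_f$.

### Choice of blocks

Take $M=\lfloor K/(\kappa+\frac12)\rfloor$ blocks, each of dimension $\kappa$ or $\kappa+1$. Each dimension occurs $(\frac12+o(1))M$ times. Let
$$\nu_l=\lfloor\kappa_ls\rfloor+a_l,\qquad a_l\in\{-1,0,1,2\}.$$
This allows eight types. Reserve $\lfloor M/20\rfloor$ blocks for each type.

We need $\sum\nu_l=r$, which prescribes a value of $\sum a_l$ in $[-2,M+2]$. The reserved blocks contribute about $M/5$. The remaining blocks can contribute any integer between about $-3M/5$ and $6M/5$, so the prescribed value can be attained. The blocks of each type now contain $\Omega(r)$ points in total.

### Two dimension estimates

For $\Phi\in(W\otimes U_l)^*$, write $\Phi^{\mathsf T}:U_l\to W^*$ for its transpose. For a subspace $U_0\subset U_l$, put
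$$\mathcal F_l(U_0)=\{\Phi\in\mathcal F_l:\Phi^{\mathsf T}(U_0)=0\}.$$

**Lemma 5.1.** *We have $\dim\mathcal F_l=\kappa_l(r-\nu_l)+O(u)$. There is a constant $\varepsilon'>0$ such that every nonzero $U_0\subset U_l$ of codimension $\rho\ge1$ satisfies*
$$\dim\mathcal F_l(U_0)\le\rho r-\varepsilon'us.$$

*Proof.* By (I), $\dim\mathcal F_l=\kappa_lD-\nu_l(u+\kappa_l)$. This gives the first assertion.

The subspace $U_0$ may depend on the points. Put $\kappa_0=\dim U_0$. A projection $U_l\to\mathbb C^\rho$ with kernel $U_0$ can be defined over a field of transcendence degree at most $\rho\kappa_0$. By (G) and (4), at least
$$\nu_l-\rho\kappa_0\ge\rho s+\kappa_0s/2$$
terms of the block project to generic terms of $W\otimes\mathbb C^\rho$. Since $\rho D=\rho r+\rho us+O(\rho)$, it suffices to show that their tangent spaces span at least $\rho us+\Omega(us)$ dimensions.

If $\rho\ge\rho_0$, apply (I) to $\lfloor\rho s+\varepsilon s\rfloor$ of these terms.

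If $\rho<\rho_0$, put $j=\lfloor(1+\varepsilon)\rho_0s\rfloor$. The tangent spaces at $j$ generic terms of $W\otimes\mathbb C^{\rho_0}$ are independent, and they lie in $(\sum T_{y_i})\otimes\mathbb C^{\rho_0}$. So $j$ generic tangent spaces of $Y$ span at least $ju/\rho_0\ge(1+\varepsilon)us-u$ dimensions. We have at least $\kappa s/4\ge\rho j$ generic terms. Specializing $j$ of them to each coordinate slice of $W\otimes\mathbb C^\rho$ gives the required bound. ∎

Call a point $y_j$ *bad* for a subspace $\Lambda\subset W^*$ if $\Lambda\to T_{y_j}^*$ is not injective. The next lemma controls common zeros through singular loci, an idea that goes back to Birch [Bi].

**Lemma 5.2.** *Let $y=(y_j)$ be $t\ge r/2$ points of $Y$, generic over $k$. Let $\Lambda\subset W^*$ vanish at these points and have dimension $\lambda\le2\kappa+2$. Suppose $\Lambda$ is defined over $k(p)$ for a tuple $p$, and $t'$ of the points are bad for $\Lambda$. Then*
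$$\operatorname{td}(p/k)\ \ge\ \lambda t+t'+\operatorname{td}(p/k(y)).$$

*Proof.* By (4), Lemma 2.3 applies with $c=4\kappa+4$ to every nonzero $h\in\Lambda$. So the union of the loci $\operatorname{Sing}h$, over $h\in\mathbb P(\Lambda)$, has codimension at least $c+2-\lambda\ge\lambda+1$. Outside this union, the zero set of $\Lambda$ in $Y^\circ$ is smooth of codimension $\lambda$. Hence
$$\operatorname{td}(y/k(p))\le t\dim Y-\lambda t-t'.$$
Now compute $\operatorname{td}(p,y/k)$ in both orders. ∎

Apply this to a nonzero $G\in\mathcal N_{l'}$. Take $p=G$ and $\Lambda=\operatorname{im}G^{\mathsf T}$. Let $k$ be generated by the data of block $l'$, and use the $r-\nu_{l'}$ other points. With $U_0=\ker G^{\mathsf T}$ and $\rho=\dim\Lambda$, we get
$$\rho(r-\nu_{l'})+t'+\operatorname{td}(G/k(y))\le\dim\mathcal F_{l'}(U_0)+O(\kappa^2).$$
Since $\rho\nu_{l'}=o(us)$, Lemma 5.1 forces $U_0=0$. It then gives $t'+\operatorname{td}(G/k(y))=O(u)$. Applying this also to a generic element of $\mathcal N_{l'}$, we obtain:

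**(II)** $\dim\mathcal N_{l'}=O(u)$. For every nonzero $G\in\mathcal N_{l'}$, the map $G^{\mathsf T}$ is injective, and only $O(u)$ points outside $S_{l'}$ are bad for its image.

### Case 1: some $v_j^l$ with $j\notin S_l$ is nonzero

Choose $l'$ with $G=F^{l'}\ne0$, and put $\Lambda_0=\operatorname{im}G^{\mathsf T}$. By (L2), we may replace $l$ by any block of the same type. These blocks contain $\Omega(r)$ points, and $u=o(r)$. So by (II) we can choose $l\ne l'$ such that $\varrho_i=\kappa_{l'}$ for at least half of the $i\in S_l$. By (L2) again, $\gamma_j\ne0$ for $\Omega(r)$ indices $j\in J$.

Lemma 4.1 and (4) give
$$\dim\mathcal M\ge\nu_l\kappa_{l'}/2-O(u)>\kappa_l\kappa_{l'}.$$
So $\mathcal M$ is strictly larger than its subspace $\Lambda_0\otimes U_l^*$. Choose $\Phi\in\mathcal M$ outside that subspace, and put $U_0=(\Phi^{\mathsf T})^{-1}(\Lambda_0)$. Its codimension $\rho$ in $U_l$ is positive. After subtracting an element of $\Lambda_0\otimes U_l^*$, we may assume $\Phi^{\mathsf T}(U_0)=0$. The space
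$$\Lambda=\Lambda_0\oplus\operatorname{im}\Phi^{\mathsf T}$$
has dimension $\kappa_{l'}+\rho$ and vanishes at $y_1,\dots,y_r$.

Let $k$ be generated by the data of blocks $l$ and $l'$, and put $p=(G,U_0,\Phi)$. The form $\Phi$ vanishes on $W\otimes U_0$, and on $y_i\otimes U_l+T_i^G\otimes c_i$ for $i\in S_l$. These conditions define a linear space over $k(G,U_0)$, in which $\mathcal F_l(U_0)$ has codimension at most $\nu_l\kappa_{l'}$. Since $G\in\mathcal F_{l'}$, it follows that
$$\operatorname{td}(p/k)\le\kappa_{l'}r+\dim\mathcal F_l(U_0)+O(\kappa^2s).$$
Apply Lemma 5.2 to the $r-O(\kappa s)$ points indexed by $J$. The number $t'$ of them that are bad for $\Lambda$ satisfies
$$t'\le\dim\mathcal F_l(U_0)-\rho r+O(\kappa^2s).$$

If $U_0\ne0$, the right side is negative by Lemma 5.1 and (4). So $U_0=0$, and $t'=O(\kappa^2s)=o(r)$.

On the other hand, let $j\in J$ with $\gamma_j\ne0$. Then $\Phi^{\mathsf T}\gamma_j\notin\Lambda_0$. This form vanishes on $T_j^G$, so it agrees on $T_{y_j}$ with an element of $\Lambda_0$. Thus $y_j$ is bad for $\Lambda$. Hence $t'=\Omega(r)$, a contradiction.

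### Case 2: $v_j^l=0$ whenever $j\notin S_l$

By (L2), there is a block with
$$\sum_{i\in S_l}v_i^l=z^l,\qquad v_i^l\ne0\ \text{ for every }i\in S_l.$$
In case (a) this contradicts (I). For (b) and (c), work in the format $W\otimes U_l$ and drop the superscripts. Put $\bar V_f=V_f/A_f(x_0)$, and use bars for objects in the quotient format.

Each summand of $\varphi^2x_0+\psi x_0$ leaves at least one factor untouched, because $d\ge3$. So $z$ maps to zero in $\bigotimes\bar V_f$. The spaces $T_{\bar x_i}$, $i\in S_l$, are independent by (I). Hence every $v_i$ lies in the kernel of the surjection $T_{x_i}\to T_{\bar x_i}$. This kernel has dimension $\sum L_f^2$, so it equals
$$\bigoplus_fA_f(x_0)\otimes\Xi_f(x_i).$$
Write $v_i=\sum_fv_{i,f}$ accordingly.

Fix $f$. Contract factor $f$ with a general functional, and project every other factor to its quotient. The image of $v_i$ lies in $\Xi_f(\bar x_i)$, and is nonzero exactly when $v_{i,f}\ne0$.

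The image of $z$ lies in $\bar X_f$. Indeed, for $d\ge4$ no summand of $\varphi^2x_0+\psi x_0$ survives. For $d=3$ only $2\varphi_g\varphi_hx_0$ survives, where $\{f,g,h\}=\{1,2,3\}$, and this is a term.

Lemma 2.1 applies to the $\nu_l$ terms $\bar x_i$. For $f=d$ this holds because $\nu_l+u=o(D)$. For $f<d$, the ambient dimension is $(1+o(1))\kappa D/n_f$. The ratio of $\nu_lL_f$ to it is
$$(1+o(1))L_fn_f/m\le(1+o(1))/(1+\delta'),$$
and the ratio of $\dim\bar X_f$ to it tends to zero.

So for each $f$, at most one $v_{i,f}$ is nonzero. At most $d$ of the $v_i$ are therefore nonzero, which contradicts $\nu_l>d$. This proves Theorems 1 and 2. ∎

## 6. Proof of Proposition 3.1 for Theorem 3

Here $L=1$. Take $K=n_d\ge3$. The hypothesis gives $m^2=o(s)$ and $m^3=o((K-1)s)$.

We use the stationarity lemma of [BC], which extends ideas of Ådlandsvik and Nenashev. For a Segre cone $Y\subset W$ it reads as follows. Let $O_y\subset W$ be a subspace depending equivariantly on $y$. For generic points, put
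$$b_j=\dim\Big(O_{y_0}\cap\sum_{i=1}^jT_{y_i}\Big).$$
If $b_j=b_{j+1}>0$, then $\sum_{i=1}^jT_{y_i}=W$. Consequently,
$$b_j=0\quad\text{whenever}\quad(j+\dim O_y)\dim Y<\dim W.\tag{5}$$
We apply this with $O_y=T_y$, and with the second osculating space, which is the span of all $\varphi\psi y$. Let $O$ be the second osculating space at $y_0$. Then $\dim O\le(u+1)(u+4)/2\le mu$.

### Choice of blocks

Take all $U_l$ one-dimensional, and identify $W\otimes U_l$ with $W$. Then $z^l\in O$. Give $\lfloor s\rfloor-2m$ points to each of $\lfloor K/2\rfloor$ *light* blocks. Divide the remaining points evenly among the other, *heavy*, blocks. A heavy block has between $s+1$ and $s+3m$ points.

We have $D-(u+1)s=(K-1)s$. So (5) shows that $O+\sum_{i\in S_l}T_{y_i}$ is a direct sum for every block. The points $y_j$ with $j\notin S_l$ each add one dimension until $W$ is spanned. The total count is
$$\nu_l(u+1)+(r-\nu_l)=D+(\nu_l-s)u+e,\qquad|e|\le2.$$
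Hence $\mathcal N_l=0$ for a heavy block. For a light block, $\dim\mathcal N_l=O(m^2)$, and the tangent spaces, the other points and $O$ are independent. In particular, all $v_i^l$ vanish in a light block.

By (L1), we can therefore choose a light block $l'$ with $G=F^{l'}\ne0$, and a heavy block $l$ in which (3) is nontrivial. Any $D-\nu_l(u+1)-\dim O$ of the points outside $S_l$ are independent modulo $O+\sum_{i\in S_l}T_{y_i}$. So $\gamma_j\ne0$ for all but $O(m^2)$ indices $j\in J$.

### The form $G$ is irreducible

Suppose $G=h_1h_2$, where $h_1,h_2$ are multilinear in complementary sets of factors. Let the two Segre cones have dimensions $m_1,m_2$ and ambient dimensions $D_1\le D_2$.

The form $h_1$ vanishes at fewer than $D_1\le\sqrt D=o(s)$ of the generic points. So $h_2$ is singular at $(1-o(1))s$ generic points, and vanishes at $(1-o(1))(K-1)s$ further ones. By (5), $j$ generic tangent spaces of the second cone span at least $\min(jm_2,\,D_2-2m^2)$ dimensions. Put $a=m_2+K-1\ge4$. Since $m^2=o(s)$, the conditions on $h_2$ have rank at least $\min(D_2,(1-o(1))as)$. But
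$$D_2=\frac{s(a+m_1-1)}{D_1}\le\frac{s(a+D_1-1)}{D_1}\le\frac{s(a+1)}2\le\frac58\,as.$$
So $h_2=0$, a contradiction.

Thus $Z=Y\cap\ker G$ is an irreducible hypersurface in $Y$. Its tangent space at a generic point $y$ is $T_y\cap\ker G$. The only linear forms vanishing on $Z$ are the multiples of $G$.

### Two incompatible bounds on $\dim\mathcal M$

Let $k$ be generated by the data of block $l'$. Then
$$\operatorname{td}(G/k)\le\dim\mathcal F_{l'}=r-\nu_{l'}+O(m^2).$$
List the points outside $S_{l'}$, with those of $S_l$ first. By (G), all but $O(m^2)$ of them are generic on $Z$ over $k(G)$ and the preceding points. In particular, $\varrho_i=1$ for all but $O(m^2)$ indices $i\in S_l$. Lemma 4.1 gives
$$\dim\mathcal M\ge s-O(m^2).\tag{6}$$

For an upper bound, start with the forms that vanish on $T_i^G$ for $i\in S_l$ and on $y_i$ for $i\in S_{l'}$. This space contains $G$, and its dimension is at most
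$$D-\nu_l(u+1)-\nu_{l'}+\nu_l=|J|+\nu_l+O(m^2).$$
Now impose vanishing on $T_j^G$, one index at a time, for those $j\in J$ for which $\gamma_j\ne0$ and $y_j$ is generic on $Z$ in the above sense. There are $|J|-O(m^2)$ such indices.

While the current space has dimension at least three, it contains two forms whose ratio is nonconstant on $Z$. These forms are independent on a generic tangent space of $Z$. So each step lowers the dimension by at least two. Therefore
$$\dim\mathcal M\le\max\big(2,\ \nu_l-|J|+O(m^2)\big).$$
Since $K\ge3$, we have $|J|=r-\nu_l-\nu_{l'}\ge\nu_l-O(m)$. Hence $\dim\mathcal M=O(m^2)$. This contradicts (6), because $m^2=o(s)$, and proves Theorem 3. ∎

## References

[AOP] H. Abo, G. Ottaviani, C. Peterson, *Induction for secant varieties of Segre varieties*, Trans. Amer. Math. Soc. 361 (2009), 767–792.

[BC] A. Taveira Blomenhofer, A. Casarotti, *Nondefectivity of invariant secant varieties*, arXiv:2312.12335.

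[BCO] C. Bocci, L. Chiantini, G. Ottaviani, *Refined methods for the identifiability of tensors*, Ann. Mat. Pura Appl. 193 (2014), 1691–1702.

[BCS] P. Bürgisser, M. Clausen, M. A. Shokrollahi, *Algebraic Complexity Theory*, Springer, 1997, Chapter 20.

[Bi] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. London A 265 (1962), 245–263.

[CC] L. Chiantini, C. Ciliberto, *Weakly defective varieties*, Trans. Amer. Math. Soc. 354 (2002), 151–178.

[CGG] M. V. Catalisano, A. V. Geramita, A. Gimigliano, *Secant varieties of $\mathbb P^1\times\dots\times\mathbb P^1$ ($n$-times) are not defective for $n\ge5$*, J. Algebraic Geom. 20 (2011), 295–327.

[COV] L. Chiantini, G. Ottaviani, N. Vannieuwenhoven, *An algorithm for generic and low-rank specific identifiability of complex tensors*, SIAM J. Matrix Anal. Appl. 35 (2014), 1265–1287.

[DD] I. Domanov, L. De Lathauwer, *On uniqueness and computation of the decomposition of a tensor into multilinear rank-$(1,L_r,L_r)$ terms*, arXiv:1808.02423.

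[Fr] S. Friedland, *On the generic and typical ranks of 3-tensors*, arXiv:0805.3777.

[Li] T. Lickteig, *Typical tensorial rank*, Linear Algebra Appl. 69 (1985), 95–120.

[MM] A. Massarenti, M. Mella, *Bronowski's conjecture and the identifiability of projective varieties*, arXiv:2210.13524.

[St] V. Strassen, *Rank and optimal computation of generic tensors*, Linear Algebra Appl. 52/53 (1983), 645–685.
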